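\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint,mathrsfs,enumitem}
\usepackage[left=3.2cm,right=3.2cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\setenumerate{label={\rm (\alph{*})}}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\sg}{\varepsilon}
\newcommand{\rsym}{\R^{n\times n}_{\mathrm{sym}}}
\newcommand{\bd}{\mathrm{BD}}
\newcommand{\bv}{\mathrm{BV}}
\newcommand{\ball}{\mathrm{B}}
\newcommand{\hold}{\mathrm{C}}
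\newcommand{\sobo}{\mathrm{W}}
\newcommand{\lebe}{\mathrm{L}}
\newcommand{\locc}{\mathrm{loc}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\dimH}{\dim_{\mathscr{H}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[The singular set for symmetric quasiconvex functionals]{The Singular Set for\\ Symmetric Quasiconvex Functionals on BD}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of \textsc{Gmeineder}, $\bd$-minimisers of strongly symmetric quasiconvex functionals of linear growth are of class $\hold^{1,\alpha}$ outside a closed Lebesgue nullset. Under the same hypotheses we prove that the singular set is negligible for the Hausdorff measure with gauge $r^{n}(\log\frac1r)^{\gamma}$, for every $\gamma<\frac14$. We then show that, in contrast with superlinear growth, there is no dimension reduction: for large $n$ there are a smooth such integrand and a minimiser whose singular set has Hausdorff dimension $n$. For full gradients the example exists for all $n\geq2$. It also yields Lipschitz minimisers of smooth strongly polyconvex integrals whose singular sets have dimension arbitrarily close to $n$.
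\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Aims and scope}
Let $\Omega\subset\R^{n}$, $n\geq2$, be open and bounded. Models of plasticity lead to variational integrals
\begin{align}\label{eq:functional}
F[v]:=\int_{\Omega}f(\sg(v))\dif x,\qquad \sg(v):=\tfrac12(\nabla v+\nabla v^{\top}),
\end{align}
whose integrand $f\colon\rsym\to\R$ grows linearly. Their minimisers are sought in $\bd(\Omega)$, the space of those $u\in\lebe^{1}(\Omega;\R^{n})$ whose distributional symmetric gradient $\E u$ is a finite measure. For strongly symmetric quasiconvex $f$, \textsc{Gmeineder} \cite{G} proved that minimisers are regular outside a relatively closed set of Lebesgue measure zero. He left open whether the Hausdorff dimension of this set can be estimated, see \cite[Sec.~5.5]{G}.

This paper gives an answer in two parts. The hypotheses of \cite{G} force the singular set to be smaller than a general nullset, by a power of a logarithm. They do not force its dimension to be less than $n$.

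\subsection{Symmetric quasiconvexity and minimality}
Put $Q:=(0,1)^{n}$, $\jb{z}:=\sqrt{1+|z|^{2}}$ and $V(z):=\jb{z}-1$. A function $g\in\hold(\rsym)$ is \emph{symmetric quasiconvex} if $g(z)\leq\int_{Q}g(z+\sg(\varphi))\dif x$ for all $z\in\rsym$ and $\varphi\in\hold_{c}^{\infty}(Q;\R^{n})$. The hypotheses of \cite{G} are:
\begin{enumerate}[label={\rm(H\arabic*)}]
\item\label{H1} $f\in\hold^{2,1}_{\locc}(\rsym)$,
\item\label{H2} $|f(z)|\leq L(1+|z|)$ for some $L>0$ and all $z$,
\item\label{H3} $f-\ell V$ is symmetric quasiconvex for some $\ell>0$.
\end{enumerate}
Write $\E u=\mathscr{E}u\,\mathscr{L}^{n}+\E^{s}u$ for the Lebesgue decomposition and $f^{\infty}(z):=\limsup_{t\to\infty}f(tz)/t$. Following \textsc{Rindler} \cite{Ri}, one extends \eqref{eq:functional} to $\bd$ by means of the measure
\begin{align*}
f(\E u):=f(\mathscr{E}u)\,\mathscr{L}^{n}+f^{\infty}\Big(\frac{\mathrm{d}\E^{s}u}{\mathrm{d}|\E^{s}u|}\Big)|\E^{s}u|.
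\end{align*}
A map $u\in\bd_{\locc}(\Omega)$ is a \emph{local $\bd$-minimiser} if
\begin{align}\label{eq:min}
\int_{\Omega'}f(\E u)\leq\int_{\Omega'}f(\E v)+\int_{\partial\Omega'}f^{\infty}\big((u-v)\odot\nu\big)\dif\mathscr{H}^{n-1}
\end{align}
for all Lipschitz domains $\Omega'\Subset\Omega$ and all $v\in\bd(\Omega')$. Here $\nu$ is the outer normal, and boundary values are inner traces. The \emph{singular set} $\Sigma_{u}$ consists of the points of $\Omega$ having no neighbourhood on which $u$ is of class $\hold^{1,\alpha}$ for all $\alpha<1$. Our starting point is the following result.

\begin{theorem}[{\textsc{Gmeineder} \cite[Thm.~1.3]{G}}]\label{thm:G}
Assume \ref{H1}--\ref{H3}. For each $M>0$ there are $\epsilon_{M},R_{M}>0$, depending on $n$, $f$ and $M$, with the following property. If $u$ is a local $\bd$-minimiser, $\ball(x,r)\Subset\Omega$, $r<R_{M}$ and
\begin{align*}
|(\E u)_{x,r}|<M,\qquad\fint_{\ball(x,r)}|\E u-(\E u)_{x,r}|<\epsilon_{M},
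\end{align*}
then $\ball(x,\frac r2)\cap\Sigma_{u}=\emptyset$. In particular, $\mathscr{L}^{n}(\Sigma_{u})=0$.
\end{theorem}

\subsection{Contextualisation and overview}
Partial regularity for quasiconvex integrals goes back to \textsc{Evans} \cite{Ev}, and to \textsc{Gmeineder \& Kristensen} \cite{GK} for linear growth on $\bv$. Theorem~\ref{thm:G} has been extended to more general differential operators by \textsc{B\"arlin \& Ke\ss ler} \cite{BK}, \textsc{Franceschini} \cite{Fr} and \textsc{Irving, Li \& Rai\c{t}\u{a}} \cite{ILR}. In all of these works the singular set is shown to be a Lebesgue nullset. The dimension estimates for linear growth that we know of require convexity, see for instance \cite{G20,BGS}.

More is known for growth of order $p\geq2$. \textsc{Kristensen \& Mingione} \cite{KM} combined the Caccioppoli inequality with a square function estimate of \textsc{Dorronsoro} \cite{Dor}. They obtained that the singular set of a \emph{Lipschitz} minimiser is uniformly porous, and so has dimension at most $n-\delta$. Recently \textsc{De Filippis, Kristensen, Mingione \& Strong} \cite{DKMS} proved such a dimension bound without the Lipschitz assumption, for integrands with $|f''(z)|\leq C\jb{z}^{p-2}$. Their proof uses a Caccioppoli inequality that is quadratic for small perturbations, uniformly in the size of the gradient. Hypotheses \ref{H1}--\ref{H3} give no such uniformity.

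The known examples are far from these bounds. Critical points can be nowhere $\hold^{1}$ \cite{MSv}, but the singular \emph{minimisers} of smooth convex integrals in \cite{SY,MS} have a point singularity in dimension $n\geq3$. \textsc{Guerra \& Tione} \cite{GT} have recently constructed a Lipschitz minimiser of a smooth strongly polyconvex integral with a point singularity in the plane, which gives $\dimH\Sigma_{u}=n-2$. They record it as a long-standing problem to improve the bound of \cite{KM} or to show that this is impossible.

\subsection{Main results}
Let $\mathscr{H}^{h_{\gamma}}$ be the Hausdorff measure with gauge $h_{\gamma}(r):=r^{n}(\log\frac1r)^{\gamma}$, and put
\begin{align*}
\Theta_{u}(x):=\limsup_{r\searrow0}\frac{|\E u|(\ball(x,r))}{\mathscr{L}^{n}(\ball(x,r))}.
\end{align*}
Theorem~\ref{thm:G} corresponds to $\gamma=0$ in our first result.

\begin{theorem}[Size of the singular set]\label{thm:size}
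Let $n\geq2$, assume \ref{H1}--\ref{H3}, and let $u$ be a local $\bd$-minimiser.
\begin{enumerate}
\item\label{it:strata} For each $M>0$ there is $\delta=\delta(n,f,M)>0$ with $\dimH\{x\in\Sigma_{u}\colon\Theta_{u}(x)\leq M\}\leq n-\delta$.
\item\label{it:log} $\mathscr{H}^{h_{\gamma}}(\Sigma_{u})=0$ for every $0<\gamma<\frac14$.
\end{enumerate}
\end{theorem}

In view of \cite{DKMS}, one would like to conclude that $\dimH\Sigma_{u}<n$. This is false: the logarithm in \ref{it:log} cannot be replaced by a power of $r$, and $\delta$ in \ref{it:strata} must depend on $M$.

\begin{theorem}[Failure of dimension reduction]\label{thm:example}
Let $n\geq132$. There are an integrand $f\in\hold^{\infty}(\rsym)$ and a local $\bd$-minimiser $u$ on $\ball(0,1)$ such that
\begin{enumerate}
\item $f$ satisfies \ref{H1}--\ref{H3}, $f'$ and $f''$ are bounded, and $f(z)\geq\frac14|z|-C$,
\item $u\in\sobo^{1,p}$ for all $p<\infty$, and $u$ is locally Lipschitz outside $\{x_{1}=x_{2}=0\}$,
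\item $\dimH(\Sigma_{u}\cap\ball(0,r))=n$ for every $0<r<1$.
\end{enumerate}
\end{theorem}

The map $u$ depends on two variables only. The bound on $n$, which we have not optimised, provides room for its components. For full gradients it therefore becomes a bound on the dimension of the target.

\begin{corollary}\label{cor:gradients}
Let $n\geq2$ and $N\geq130$, and consider $\int f(\nabla v)\dif x$ for maps $v\colon\ball(0,1)\subset\R^{n}\to\R^{N}$.
\begin{enumerate}
\item\label{it:BV} There is a smooth $f$ of linear growth, with $f-\ell V$ quasiconvex for some $\ell>0$, which has a local $\bv$-minimiser $u$ with $\dimH\Sigma_{u}=n$.
\item\label{it:p} Let $1<p<\infty$ and $s<n$. There is a smooth $f$ with $c|\xi|^{p}-C\leq f(\xi)\leq C\jb{\xi}^{p}$ and $f-\ell\jb{\cdot}^{p}$ quasiconvex for some $\ell>0$, which has a Lipschitz minimiser $u$ with $\dimH\Sigma_{u}>s$. If $p\geq2$, then also $|f''(\xi)|\leq C\jb{\xi}^{p-2}$.
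\item\label{it:poly} For $p=2$, the integrand in \ref{it:p} can be chosen such that $f-\ell|\cdot|^{2}$ is polyconvex.
\end{enumerate}
\end{corollary}

Thus, for $N\geq130$, the bounds of \cite{KM,DKMS} cannot hold with a $\delta>0$ depending only on $n$, $N$ and $p$.

Part \ref{it:strata} of Theorem~\ref{thm:size} adapts the porosity argument of \cite{KM}. The main point of \ref{it:log} is the set $\{\Theta_{u}=\infty\}$, about which Theorem~\ref{thm:G} says nothing. We treat it with a Caccioppoli inequality that has a linear right-hand side but holds uniformly in the strain, together with a weak type version of Dorronsoro's estimate on $\bd$.

For Theorem~\ref{thm:example} we construct, as in \cite{GT}, a non-negative integrand that vanishes on the range of the derivative of a given map, and we use minors to show that this range is rigid. Our map is different from theirs. It is a sum of bumps on a Whitney-type cover of the complement of a planar Cantor set. One group of components splits a vector field of constant divergence among the bumps. Together with a second group, it confines any oscillation to a single family of disjoint bumps. A third group is holomorphic on these bumps and determines all other components, which excludes oscillations altogether. The rigidity deteriorates as the dimension of the Cantor set approaches $2$. Linear growth allows us to compensate for this at large strains, where $V''$ is small.

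\subsection{Structure of the paper}
Section~\ref{sec:prelims} contains notation and two tools from real analysis. Theorem~\ref{thm:size} is proved in Section~\ref{sec:size}. In Section~\ref{sec:integrands} we construct integrands that vanish on prescribed sets, and in Section~\ref{sec:example} we prove Theorem~\ref{thm:example} and Corollary~\ref{cor:gradients}.

\section{Preliminaries}\label{sec:prelims}
\subsection{General notation}
A dot denotes the Euclidean inner product of vectors or matrices, and $a\odot b:=\frac12(a\otimes b+b\otimes a)$. We have $|a||b|\leq\sqrt2|a\odot b|$. For $\zeta\in\R^{2}$ we put $\zeta^{\perp}:=(-\zeta_{2},\zeta_{1})$. The Lebesgue measure of a set $O$ is $|O|$. Averages of functions and measures are taken with respect to $\mathscr{L}^{n}$, and $(\mu)_{x,r}:=\mu(\ball(x,r))/|\ball(x,r)|$. In a space of matrices, $\BB_{R}$ is the closed ball of radius $R$ about $0$. Positive constants $c,C$ may change from line to line.

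\subsection{Functions of measures and $V$-function estimates}
For traces, the Gau\ss--Green formula and the Poincar\'e inequality on $\bd$ we refer to \cite{ACD} and \cite[Sec.~2.2]{G}. A symmetric quasiconvex $g$ of linear growth is convex in all directions $a\odot b$, and hence Lipschitz. For such $g$, the functional $v\mapsto\int_{\Omega}g(\E v)$ is continuous under area-strict convergence, that is, when $v_{j}\to v$ in $\lebe^{1}$ and $\jb{\E v_{j}}(\Omega)\to\jb{\E v}(\Omega)$; see \cite[Lem.~2.6]{G}.

For $z,z_{0}\in\rsym$ we put $V(z|z_{0}):=V(z)-V(z_{0})-V'(z_{0})\cdot(z-z_{0})$. Then
\begin{align}\label{eq:Vrel}
V(z|z_{0})=\jb{z}-\frac{1+z\cdot z_{0}}{\jb{z_{0}}}=\frac{\jb{z}}{2}\left|\frac{(1,z)}{\jb{z}}-\frac{(1,z_{0})}{\jb{z_{0}}}\right|^{2}.
\end{align}
In particular, $V(\E u|z_{0})=\jb{\E u}-\jb{z_{0}}^{-1}(\mathscr{L}^{n}+z_{0}\cdot\E u)$ is a non-negative measure. From \eqref{eq:Vrel} and $2\jb{z}\jb{z_{0}}\leq\jb{z}^{2}+\jb{z_{0}}^{2}$ we get
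\begin{align}\label{eq:Vbounds}
\frac{\jb{z}}{2}\Big(\frac1{\jb{z}}-\frac1{\jb{z_{0}}}\Big)^{2}\leq V(z|z_{0})\leq\frac{|z-z_{0}|^{2}}{2\jb{z_{0}}}.
\end{align}
Moreover, $V(z)$ is comparable to $\min\{|z|,|z|^{2}\}$, and by \cite[Lem.~5.1]{G},
\begin{align}\label{eq:Vlower}
V(z|z_{0})\geq c\jb{z_{0}}^{-3}V(z-z_{0}).
\end{align}

\subsection{A truncation lemma}
Let $P$ be either the identity on $\rsym$ or the orthogonal projection onto $J^{\perp}$, where $J\in\rsym$ has rank at least $3$. Put $\A\varphi:=P\sg(\varphi)$. For $a,\xi\in\mathbb{C}^{n}\setminus\{0\}$ the matrix $a\odot\xi$ has rank $1$ or $2$, so $P(a\odot\xi)\neq0$. Thus $\A$ is $\mathbb{C}$-elliptic. By \cite[Secs.~2 and~3]{BDG}, its nullspace is a finite dimensional space of polynomials, and on balls $\ball$ of radius $r$,
\begin{align}\label{eq:Apoincare}
\min_{\pi\in\ker\A}\int_{\ball}|\varphi-\pi|\dif x\leq Cr\int_{\ball}|\A\varphi|\dif x.
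\end{align}
The next lemma is a version of the Lipschitz truncation of \textsc{Acerbi \& Fusco} \cite{AF} and \textsc{Zhang} \cite{Zh}.

\begin{lemma}\label{lem:trunc}
Let $\varphi\in\hold_{c}^{\infty}(\R^{n};\R^{n})$ and $\lambda>0$. There are a bounded open set $O$ and $\psi\in\sobo^{1,2}(\R^{n};\R^{n})$ such that $\psi=\varphi$ and $\nabla\psi=\nabla\varphi$ a.e.\ outside $O$, and
\begin{gather*}
|O|\leq\frac{C}{\lambda}\int_{\{|\A\varphi|>\lambda\}}|\A\varphi|\dif x,\qquad|\A\psi|\leq C\lambda,\\
\|\nabla\psi\|_{\lebe^{2}}\leq C\|\A\psi\|_{\lebe^{2}},\qquad\int_{O}\frac{|\varphi-\psi|}{\dist(x,\R^{n}\setminus O)}\dif x\leq C\lambda|O|.
\end{gather*}
The constant $C$ depends only on $n$ and $P$.
\end{lemma}

\begin{proof}
Let $O$ be the set where the uncentred maximal function of $|\A\varphi|$ exceeds $2\lambda$. The bound on $|O|$ is the maximal inequality. Take a Whitney cover of $O$ by balls $\ball_{j}$ of bounded overlap, with radii $r_{j}$ comparable to $\dist(\ball_{j},\R^{n}\setminus O)$. Let $(\rho_{j})$ be a subordinate partition of unity with $|\nabla\rho_{j}|\leq C/r_{j}$.

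A fixed multiple of $\ball_{j}$ meets $\R^{n}\setminus O$, so \eqref{eq:Apoincare} gives $\pi_{j}\in\ker\A$ with $\fint_{2\ball_{j}}|\varphi-\pi_{j}|\leq C\lambda r_{j}$. If $\ball_{j}$ meets $\ball_{k}$, then $r_{j}$ and $r_{k}$ are comparable, and $2\ball_{j}\cap2\ball_{k}$ contains a ball of comparable radius. Since the polynomials have bounded degree, $|\pi_{k}-\pi_{j}|\leq C\lambda r_{j}$ on $\ball_{j}$.

Put $\psi:=\varphi-\sum_{j}\rho_{j}(\varphi-\pi_{j})$. The last estimate follows by summation. The series converges in $\lebe^{1}$, and so does the series obtained by applying $\A$ to each term. Hence $\A\psi=\A\varphi$ outside $O$, while $\A\psi=\sum_{k}P(\nabla\rho_{k}\odot(\pi_{k}-\pi_{j}))$ on $\ball_{j}$. This gives $|\A\psi|\leq C\lambda$. As $\psi$ has compact support and $\A$ is elliptic, Plancherel's theorem yields $\psi\in\sobo^{1,2}$ and the $\lebe^{2}$-estimate.
\end{proof}

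\subsection{A square function estimate on $\bd$}
For $v\in\lebe^{1}_{\locc}$ we define
\begin{align*}
\beta_{v}(x,r):=\min_{a\text{ affine}}\fint_{\ball(x,r)}\frac{|v-a|}{r}\dif y,\qquad\mathcal{S}v(x):=\Big(\int_{0}^{\infty}\beta_{v}(x,r)^{2}\,\frac{\mathrm{d}r}{r}\Big)^{\frac12}.
\end{align*}
\textsc{Dorronsoro}'s theorem \cite{Dor} states that $\|\mathcal{S}v\|_{\lebe^{2}}\leq C\|\nabla v\|_{\lebe^{2}}$ for compactly supported $v\in\sobo^{1,2}(\R^{n})$; see also \cite[Lem.~2.1]{DKMS}. The Calder\'on--Zygmund method gives the following endpoint version.

\begin{lemma}\label{lem:weak}
If $v\in\bd(\R^{n})$ has compact support, then $|\{\mathcal{S}v>\lambda\}|\leq C(n)\lambda^{-1}|\E v|(\R^{n})$ for all $\lambda>0$.
\end{lemma}

\begin{proof}
By mollification and Fatou's lemma we may assume that $v$ is smooth. Apply Lemma~\ref{lem:trunc} to $\varphi=v$ with $\A=\sg$, and put $e:=\|\sg(v)\|_{\lebe^{1}}$. Then $\lambda|O|\leq Ce$ and
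\begin{align*}
\|\mathcal{S}\psi\|_{\lebe^{2}}^{2}\leq C\|\sg(\psi)\|_{\lebe^{2}}^{2}\leq C\lambda(e+\lambda|O|)\leq C\lambda e.
\end{align*}
For $b:=v-\psi$ we take $a=0$ in the definition of $\beta_{b}$. Minkowski's inequality then gives $\mathcal{S}b(x)\leq C\int_{O}|b(y)||x-y|^{-n-1}\dif y$, and so
\begin{align*}
\int_{\R^{n}\setminus O}\mathcal{S}b\dif x\leq C\int_{O}\frac{|b(y)|}{\dist(y,\R^{n}\setminus O)}\dif y\leq Ce.
\end{align*}
Since $\mathcal{S}v\leq\mathcal{S}\psi+\mathcal{S}b$, Chebyshev's inequality concludes the proof.
\end{proof}

\section{The size of the singular set: Proof of Theorem~\ref{thm:size}}\label{sec:size}
Throughout this section $u$ is a local $\bd$-minimiser, and
\begin{align*}
m(x,r):=\fint_{\ball(x,r)}\jb{\E u}\geq1.
\end{align*}
Hypothesis \ref{H1} enters only through Theorem~\ref{thm:G}.

\subsection{A Caccioppoli inequality that is uniform in the strain}
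\begin{proposition}\label{prop:cacc}
Assume \ref{H2} and \ref{H3}. For every ball $\ball(x,2r)\Subset\Omega$ there is $z\in\rsym$ such that, with $C=C(n,L/\ell)$,
\begin{align}\label{eq:cacc}
\fint_{\ball(x,r)}V(\E u|z)\leq C\beta_{u}(x,2r)\qquad\text{and}\qquad\jb{z}+\beta_{u}(x,2r)\leq Cm(x,2r).
\end{align}
\end{proposition}

\begin{proof}
Let $a$ attain the minimum in $\beta_{u}(x,2r)$, and put $z:=\sg(a)$ and $\ball_{s}:=\ball(x,s)$. The Poincar\'e inequality gives $\beta_{u}(x,2r)\leq Cm(x,2r)$. If $\rho$ is a standard mollifier adapted to $\ball_{2r}$, then $z=\int\rho\dif\E u+\int\nabla\rho\odot(u-a)\dif y$. This proves the second estimate.

For a.e.\ $s\in(r,2r)$ the inner trace of $u$ on $\partial\ball_{s}$ is the restriction of $u$. For such $s$ put $I(s):=\int_{\partial\ball_{s}}|u-a|\dif\mathscr{H}^{n-1}$. Testing \eqref{eq:min} on $\ball_{s}$ with $a$ gives
\begin{align*}
\int_{\ball_{s}}f(\E u)\leq f(z)|\ball_{s}|+\Lip(f)I(s).
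\end{align*}
Next, let $g:=f-\ell V$. The mollifications of $a+\mathbf{1}_{\ball_{s}}(u-a)$ eventually belong to $a+\hold_{c}^{\infty}(\ball_{2r};\R^{n})$, and they converge area-strictly. Hence \ref{H3} implies
\begin{align*}
\int_{\ball_{s}}g(\E u)\geq g(z)|\ball_{s}|-\Lip(g)I(s).
\end{align*}
Subtracting, we find $\int_{\ball_{s}}V(\E u)-V(z)|\ball_{s}|\leq CI(s)$. By the Gau\ss--Green formula, $|\E(u-a)(\ball_{s})|\leq I(s)$. As $|V'|\leq1$, it follows that
\begin{align*}
\int_{\ball_{r}}V(\E u|z)\leq\int_{\ball_{s}}V(\E u|z)\leq CI(s).
\end{align*}
It remains to average over $s\in(r,2r)$.
\end{proof}

\subsection{Points of finite density}
\begin{proof}[Proof of Theorem~\ref{thm:size}\,\ref{it:strata}]
The set in question is covered by countably many sets
\begin{align*}
K:=\{x\in\Sigma_{u}\colon\dist(x,\partial\Omega)>\rho\text{ and }m(x,r)\leq M+2\text{ for all }r\leq\rho\},\qquad0<\rho<R_{M+2}.
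\end{align*}
Fix one of them, and let $x\in K$ and $r\leq\rho$. By \eqref{eq:cacc}, \eqref{eq:Vlower} and Jensen's inequality there is $z$ with
\begin{align*}
V\Big(\fint_{\ball(x,r/2)}|\E u-z|\Big)\leq C(M+2)^{3}\beta_{u}(x,r).
\end{align*}
Replacing $z$ by $(\E u)_{x,r/2}$ at most doubles the average, and $|(\E u)_{x,r/2}|<M+2$. Since $x$ is singular, Theorem~\ref{thm:G} yields $\beta_{0}=\beta_{0}(n,f,M)>0$ such that
\begin{align}\label{eq:betalower}
\beta_{u}(x,r)\geq\beta_{0}\qquad\text{for all }x\in K,\ r\leq\rho.
\end{align}

Now let $x\in K$ and $R\leq\rho/3$. Subtract a suitable rigid deformation from $u$ and multiply by a cut-off function that is supported in $\ball(x,3R)$ and equals $1$ on $\ball(x,2R)$. By the Poincar\'e inequality, the resulting map $v$ satisfies $|\E v|(\R^{n})\leq C(M+2)R^{n}$. Lemma~\ref{lem:weak} thus provides $y\in\ball(x,R/2)$ with $\mathcal{S}v(y)\leq C(M+2)$.

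Suppose that $x'\in K\cap\ball(y,\kappa R)$, where $\kappa<\frac12$. For $2\kappa R\leq r\leq R$ we have $\ball(x',r/2)\subset\ball(y,r)\subset\ball(x,2R)$. By \eqref{eq:betalower}, $\beta_{v}(y,r)=\beta_{u}(y,r)\geq2^{-n-1}\beta_{0}$, and hence
\begin{align*}
4^{-n-1}\beta_{0}^{2}\log\frac1{2\kappa}\leq\mathcal{S}v(y)^{2}\leq C(M+2)^{2}.
\end{align*}
This is impossible for small $\kappa=\kappa(n,f,M)$. For this $\kappa$, the ball $\ball(x,R)$ contains a ball of radius $\kappa R$ that misses $K$. Consequently there is $k=k(n,\kappa)$ such that, among the $k^{n}$ congruent subcubes of any sufficiently small cube, at least one misses $K$. Iteration gives $\dimH K\leq\log(k^{n}-1)/\log k<n$.
\end{proof}

\subsection{Points of infinite density}
Sets of dimension less than $n$ are $\mathscr{H}^{h_{\gamma}}$-null. Hence part \ref{it:log} of Theorem~\ref{thm:size} follows from part \ref{it:strata} and the next proposition.

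\begin{proposition}\label{prop:infinite}
Assume \ref{H2} and \ref{H3}, and let $0<\gamma<\frac14$. Then $\lim_{r\searrow0}m(x,r)$ exists and is finite for $\mathscr{H}^{h_{\gamma}}$-a.e.\ $x\in\Omega$.
\end{proposition}

\begin{proof}
Fix a compact set $K$ and an open set $\Omega'$ with $K\subset\Omega'\Subset\Omega$. Let $v\in\bd(\R^{n})$ have compact support and agree with $u$ near $\overline{\Omega'}$. Below, $j$ is a large integer, constants are independent of $j$, and $M_{j}:=2^{j/4}$.

\emph{Step 1. Selection of good radii.} The interval $I_{j}:=[\exp(-2^{j+1}),\exp(-2^{j})]$ has measure $2^{j}$ for $\mathrm{d}r/r$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:weak},
\begin{align*}
2^{-j}\int_{I_{j}}\int_{\Omega'}\min\{\beta_{u}(y,5r),M_{j}\}\dif y\,\frac{\mathrm{d}r}{r}
&\leq2^{-j/2}\int_{\Omega'}\min\{\mathcal{S}v,2^{j}\}\dif y\\
&\leq2^{-j/2}\Big(|\Omega'|+C\int_{1}^{2^{j}}\frac{\mathrm{d}\lambda}{\lambda}\Big).
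\end{align*}
So there is $r_{j}\in I_{j}$ with
\begin{align}\label{eq:goodradius}
\int_{\Omega'}\min\{\beta_{u}(y,5r_{j}),M_{j}\}\dif y\leq Cj2^{-j/2}.
\end{align}

\emph{Step 2. Exceptional sets.} Let $X_{j}:=\{x\in K\colon m(x,4r_{j})>M_{j}\}$, and let $\{x_{\alpha}\}$ be a maximal $r_{j}$-separated subset of $K\setminus X_{j}$. Proposition~\ref{prop:cacc}, applied on $\ball(x_{\alpha},4r_{j})$, gives matrices $z_{\alpha}$ with $\jb{z_{\alpha}}\leq CM_{j}$. Define the measure
\begin{align*}
\sigma_{j}:=\sum_{\alpha}\mathbf{1}_{\ball(x_{\alpha},2r_{j})}V(\E u|z_{\alpha}).
\end{align*}
The balls $\ball(x_{\alpha},r_{j}/2)$ are disjoint. For $y$ in such a ball, $\beta_{u}(x_{\alpha},4r_{j})\leq C\min\{\beta_{u}(y,5r_{j}),M_{j}\}$. Thus \eqref{eq:cacc} and \eqref{eq:goodradius} give $\sigma_{j}(\R^{n})\leq Cj2^{-j/2}$. Put
\begin{align*}
Y_{j}:=\{x\in K\colon(\sigma_{j})_{x,r}>j^{-4}M_{j}^{-1}\text{ for some }r\in[r_{j+1},r_{j}]\}.
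\end{align*}
By Vitali's lemma, $X_{j}\cup Y_{j}$ is covered by balls whose diameters $d_{k}\in[r_{j+1},40r_{j}]$ satisfy
\begin{align*}
\sum_{k}d_{k}^{n}\leq CM_{j}^{-1}\jb{\E u}(\Omega')+Cj^{4}M_{j}\sigma_{j}(\R^{n})\leq Cj^{5}2^{-j/4}.
\end{align*}
Since $\log(1/d_{k})\leq2^{j+2}$, we obtain $\sum_{k}h_{\gamma}(d_{k})\leq Cj^{5}2^{j(\gamma-1/4)}$. This is summable in $j$. Hence $\mathscr{H}^{h_{\gamma}}$-a.e.\ $x\in K$ belongs to only finitely many of the sets $X_{j}\cup Y_{j}$.

\emph{Step 3. Conclusion.} Let $x\in K\setminus(X_{j}\cup Y_{j})$ and choose $\alpha$ with $|x-x_{\alpha}|<r_{j}$. Let $r\in[r_{j+1},r_{j}]$ and $m:=m(x,r)$. Choose $\xi\in\rsym$ with $\jb{\xi}=m$ and $\xi\cdot z_{\alpha}=|\xi||z_{\alpha}|$. Jensen's inequality gives $|(\E u)_{x,r}|\leq|\xi|$. By \eqref{eq:Vrel} and \eqref{eq:Vbounds},
\begin{align*}
\frac m2\Big(\frac1m-\frac1{\jb{z_{\alpha}}}\Big)^{2}\leq V(\xi|z_{\alpha})\leq\fint_{\ball(x,r)}V(\E u|z_{\alpha})\leq\frac1{j^{4}M_{j}}.
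\end{align*}
We multiply by $2\jb{z_{\alpha}}\leq CM_{j}$ and use $(\log t)^{2}\leq t+t^{-1}-2$. This yields
\begin{align*}
|\log m(x,r)-\log\jb{z_{\alpha}}|\leq Cj^{-2}.
\end{align*}
So $\log m(x,\cdot)$ oscillates by at most $Cj^{-2}$ on $[r_{j+1},r_{j}]$. If this holds for all large $j$, then $\log m(x,r)$ has a finite limit as $r\searrow0$.
\end{proof}

\section{Integrands vanishing on prescribed sets}\label{sec:integrands}
\subsection{A class of rigid sets}\label{sec:rigid}
From now on $n\geq132$, and we write $x=(x',x'')\in\R^{2}\times\R^{n-2}$. Every $z\in\rsym$ splits orthogonally as
\begin{align*}
z=\iota(A)+z^{\flat},\qquad\iota(A):=\frac1{\sqrt2}\begin{pmatrix}0&A^{\top}\\A&0\end{pmatrix},\quad A\in\R^{(n-2)\times2},
\end{align*}
where $z^{\flat}$ is block diagonal. We call the eight elements $c\in(\Z/2\Z)^{3}$ \emph{colours}, and we divide the last $130$ rows of $A$ into blocks
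\begin{align*}
Z_{c}z\in\R^{8\times2},\quad\Psi_{c}z\in\R^{2\times2},\quad H_{c}z\in\R^{6\times2}\quad(c\text{ a colour}),\qquad Yz\in\R^{2\times2}.
\end{align*}
Let $J:=\iota(A)$, where $A$ has $Y$-block $I/\sqrt2$ and vanishes otherwise. Then $|J|=1$ and $J$ has rank $4$. We write $z=tJ+w$ with $t=z\cdot J$ and $w=Pz\in J^{\perp}$. The blocks $Z_{c}z,\Psi_{c}z,H_{c}z$ and $z^{\flat}$ depend only on $w$.

By a \emph{minor} we mean here a $2\times2$ minor formed from two of the $128$ rows in the blocks $Z_{c},\Psi_{c},H_{c}$. A \emph{null form} is a linear combination of minors. We regard $H_{c}w$ as a real-linear map $\mathbb{C}\to\mathbb{C}^{3}$ and denote its antilinear part by $H_{c}^{-}w$. Then
\begin{align*}
p_{c}(w):=|H_{c}w|^{2}-2|H_{c}^{-}w|^{2}
\end{align*}
is twice the sum of the determinants of the three $2\times2$ blocks of $H_{c}w$, and so it is a null form.

Let $\mu$ be a compactly supported probability measure on $J^{\perp}$, with barycentre $\bar w$ and variance $\Var(\mu):=\int|w-\bar w|^{2}\dif\mu$. We call $\mu$ \emph{admissible} if
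\begin{align}\label{eq:admissible}
\Big|\int\mathfrak{m}(w-\bar w)\dif\mu\Big|\leq\int|w^{\flat}|^{2}\dif\mu\qquad\text{for every minor }\mathfrak{m}.
\end{align}

\begin{lemma}\label{lem:admissible}
Let $w_{0}\in J^{\perp}$, and let $\psi\in\sobo^{1,2}(\R^{n};\R^{n})$ vanish outside a bounded open set $Q'$. If $P\sg(\psi)$ is bounded, then the distribution of $w_{0}+P\sg(\psi)$ under normalised Lebesgue measure on $Q'$ is admissible and has barycentre $w_{0}$.
\end{lemma}

\begin{proof}
For $z=a\odot b$ we have $\sqrt2A=a''\otimes b'+b''\otimes a'$. Hence
\begin{align*}
|\mathfrak{m}(z)|\leq\tfrac12|a'||b'||a''||b''|\leq|a'\odot b'||a''\odot b''|\leq|z^{\flat}|^{2}.
\end{align*}
The real and imaginary parts of the Fourier transform of $\sg(\psi)$ take values of this form. Therefore $|\int\mathfrak{m}(\sg(\psi))\dif x|\leq\int|\sg(\psi)^{\flat}|^{2}\dif x$. Since $\sg(\psi)$ has mean zero on $Q'$, the last integral is at most $\int_{Q'}|w_{0}^{\flat}+\sg(\psi)^{\flat}|^{2}\dif x$.
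\end{proof}

\begin{definition}
A compact set $W\subset\{w\in J^{\perp}\colon w^{\flat}=0\}$ is \emph{cellular} if the following hold.
\begin{enumerate}[label={\rm(W\arabic*)}]
\item\label{W1} Some linear function of $(Z_{c}w)_{c}$ is a non-zero constant on $W$.
\item\label{W2} For all $w\in W$, all $c$ and all $\zeta\in\R^{2}$ we have $\zeta\cdot(\Psi_{c}w)\zeta\leq|\zeta|^{2}$. If $Z_{c}w\neq0$, then $\Psi_{c}w=I$.
\item\label{W3} For each $c$ there is $G_{c}\in\hold^{\infty}(\R^{6\times2};J^{\perp})$ such that $H_{c}^{-}w=0$ and $w=G_{c}(H_{c}w)$ for all $w\in W$ with $\Psi_{c}w\neq0$.
\end{enumerate}
\end{definition}

A cellular set need not be a manifold. Nevertheless it satisfies a quadratic rigidity estimate with a smooth right-hand side.

\begin{proposition}\label{prop:rigid}
Let $W$ be cellular and contained in the interior of $\BB_{R}\subset J^{\perp}$. There are $\Lambda\geq1$ and $\Phi\in\hold_{c}^{\infty}(J^{\perp};[0,1])$, with $|\Phi'|,|\Phi''|\leq1$ and $\{\Phi=0\}\cap\BB_{R}=W$, such that
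\begin{align}\label{eq:rigid}
\Var(\mu)\leq\Lambda\int\Phi\dif\mu\qquad\text{for all admissible $\mu$ supported in }\BB_{R}.
\end{align}
\end{proposition}

\begin{proof}
Let $\Phi_{W}\geq0$ be any smooth function with zero set $W$, and put
\begin{align*}
\Phi(w):=\Phi_{W}(w)+|w^{\flat}|^{2}+\sum_{c}|Z_{c}w|^{2}\big(|\Psi_{c}w-I|^{2}+|H_{c}^{-}w|^{2}+|w-G_{c}(H_{c}w)|^{2}\big).
\end{align*}
By \ref{W2} and \ref{W3}, the zero set of $\Phi$ is $W$. It suffices to prove \eqref{eq:rigid} for this $\Phi$, since we may afterwards cut it off outside $\BB_{R}$ and multiply it by a small constant.

\emph{Step 1. An identity.} Let $w_{0}$ belong to the convex hull of $W$. By \ref{W1}, some row $\zeta:=Z_{c}^{k}w_{0}$ of some block $Z_{c}w_{0}$ is non-zero. Consider the null form and the affine function
\begin{align*}
q(w):=\zeta^{\perp}\cdot(\Psi_{c}w)(Z_{c}^{k}w)^{\perp},\qquad l(w):=\zeta^{\perp}\cdot(I-\Psi_{c}w)\zeta^{\perp}.
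\end{align*}
By \ref{W2}, $l\geq0$ on $W$, and clearly $l(w)=|\zeta|^{2}$ if $\Psi_{c}w=0$. Also by \ref{W2}, $(\Psi_{c}w-I)(Z_{c}^{k}w)^{\perp}=0$ on $W$. Therefore
\begin{align}\label{eq:identity}
q(w-w_{0})=l(w)+\zeta^{\perp}\cdot(I-\Psi_{c}w_{0})\big(Z_{c}^{k}(w-w_{0})\big)^{\perp}\qquad\text{for }w\in W.
\end{align}

\emph{Step 2. Admissible measures on $W$ are Dirac masses.} Let $\mu$ be such a measure, and use Step~1 with $w_{0}=\bar w$. The right-hand side of \eqref{eq:admissible} vanishes, and the last term of \eqref{eq:identity} has mean zero. Thus $\int l\dif\mu=0$, and so $\Psi_{c}w\neq0$ for $\mu$-a.e.\ $w$. Now \ref{W3} gives
\begin{align*}
\int|H_{c}(w-\bar w)|^{2}\dif\mu=\int p_{c}(w-\bar w)\dif\mu=0,
\end{align*}
and then $w=G_{c}(H_{c}\bar w)$ for $\mu$-a.e.\ $w$.

\emph{Step 3. Barycentres close to $W$.} Use Step~1 with $w_{0}\in W$. Then $\Psi_{c}w_{0}=I$, so $q(w-w_{0})=l(w)$ on $W$. If $w\in W\setminus\{w_{0}\}$ and $\Psi_{c}w\neq0$, then $p_{c}(w-w_{0})=|H_{c}(w-w_{0})|^{2}>0$ by \ref{W3}. If $\Psi_{c}w=0$, then $l(w)=|\zeta|^{2}$. Hence, for large $A_{1}$, the null form $p:=p_{c}+A_{1}q$ satisfies
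\begin{align}\label{eq:positive}
p(w-w_{0})>0\qquad\text{for all }w\in W\setminus\{w_{0}\}.
\end{align}
For $w\in J^{\perp}$ near $w_{0}$ we have $|Z_{c}w|\geq|\zeta|/2$. Since $w_{0}=G_{c}(H_{c}w_{0})$ and $H_{c}^{-}w_{0}=0$, the definition of $\Phi$ gives
\begin{gather*}
|w-w_{0}|^{2}\leq C\Phi(w)+C|H_{c}(w-w_{0})|^{2}\leq C'\Phi(w)+Cp_{c}(w-w_{0}),\\
|q(w-w_{0})|\leq C|w-w_{0}|\sqrt{\Phi(w)}.
\end{gather*}
By Young's inequality, $|w-w_{0}|^{2}\leq C_{1}\Phi(w)+C_{2}p(w-w_{0})$ in an open neighbourhood of $w_{0}$. On the rest of $\BB_{R}$, which is compact, $p(\cdot-w_{0})$ is positive wherever $\Phi$ vanishes, by \eqref{eq:positive}. So there are $A_{2},\kappa>0$ with
\begin{align*}
\Pi(w):=A_{2}\Phi(w)+p(w-w_{0})\geq2\kappa|w-w_{0}|^{2}\qquad\text{on }\BB_{R}.
\end{align*}
As $\Pi(w_{0})=0$, we have $\Pi'(w_{0})=0$ and $\Pi''(w_{0})\geq4\kappa$. For all $\bar w$ close enough to $w_{0}$ it follows that
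\begin{align*}
\Pi(w)-\Pi(\bar w)-\Pi'(\bar w)\cdot(w-\bar w)\geq\kappa|w-\bar w|^{2}\qquad\text{for all }w\in\BB_{R}.
\end{align*}
Indeed, this holds by Taylor's formula for $w$ in a small ball about $w_{0}$, and by continuity for the remaining $w$. We integrate against an admissible $\mu$ on $\BB_{R}$ with barycentre $\bar w$. Using $\Phi(\bar w)\geq0$, \eqref{eq:admissible} and $|w^{\flat}|^{2}\leq\Phi(w)$, we obtain
\begin{align*}
\kappa\Var(\mu)\leq A_{2}\int\Phi\dif\mu+\int p(w-\bar w)\dif\mu\leq C\int\Phi\dif\mu.
\end{align*}

\emph{Step 4. Conclusion.} By Step~3 and the compactness of $W$, \eqref{eq:rigid} holds whenever $\bar w$ lies in a certain open neighbourhood of $W$. The remaining admissible measures on $\BB_{R}$ form a weak*-compact set. By Step~2, $\int\Phi\dif\mu$ is positive on this set, and so it has a positive lower bound. As $\Var(\mu)\leq R^{2}$, the proof is complete.
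\end{proof}

\subsection{From rigidity to smooth integrands}
We now pass to a quasiconvex envelope, as in \cite{Zh}, and smooth it without losing its zeros. The regularity argument in Step~1 below is that of \textsc{Ball, Kirchheim \& Kristensen} \cite{BKK}.

\begin{proposition}\label{prop:envelope}
Let $\Phi\in\hold^{\infty}(\rsym)$ be non-negative, with $\Phi'$ and $\Phi''$ bounded. Suppose that, for some $\ell>0$,
\begin{align}\label{eq:R}
4\ell\int_{Q}V(z_{0}+\sg(\varphi)|z_{0})\dif x\leq\int_{Q}\Phi(z_{0}+\sg(\varphi))\dif x
\end{align}
for all $z_{0}\in\rsym$ and $\varphi\in\hold_{c}^{\infty}(Q;\R^{n})$. Then there is $f\in\hold^{\infty}(\rsym)$, with $f'$ and $f''$ bounded, such that $f-\ell V$ is symmetric quasiconvex and $f=0$ on $K:=\{\Phi=0\}$. Moreover, $f\geq\frac12\Phi_{0}$ for every convex $\Phi_{0}\leq\Phi$. In particular, $f\geq0$.
\end{proposition}

\begin{proof}
\emph{Step 1. The envelope.} Put $k:=\Phi-2\ell V$ and $g(z):=\inf_{\varphi}\int_{Q}k(z+\sg(\varphi))\dif x$. The integral on the left of \eqref{eq:R} equals $\int_{Q}V(z_{0}+\sg(\varphi))\dif x-V(z_{0})$. Hence
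\begin{align}\label{eq:glower}
g(z)+2\ell V(z)\geq\frac12\inf_{\varphi}\int_{Q}\Phi(z+\sg(\varphi))\dif x\geq\frac12\Phi_{0}(z).
\end{align}
So $g$ is a finite infimum of functions with uniformly bounded first and second derivatives. Thus it is Lipschitz, and $g-\frac C2|\cdot|^{2}$ is concave for some $C$. It is symmetric quasiconvex by Dacorogna's construction \cite[Ch.~6]{Dac}: for a piecewise affine test map, insert rescaled almost optimal $\varphi$ into each piece, and then approximate.

If $\hat g$ is a mollification of $g$, then $C\,\mathrm{Id}-\hat g''$ is positive semidefinite. Its diagonal entries in the orthonormal basis of normalised matrices $e_{i}\odot e_{j}$ are at most $C$, because $\hat g$ is convex in these directions. Hence $g''\in\lebe^{\infty}$.

\emph{Step 2. We have $g=k$ near $K$.} Write $k_{z}(\xi):=k(z+\xi)-k(z)-k'(z)\cdot\xi$, and let $z_{0}\in K$. By \eqref{eq:R} and \eqref{eq:Vlower},
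\begin{align*}
\int_{Q}k_{z_{0}}(\sg(\varphi))\dif x\geq2\ell\int_{Q}V(z_{0}+\sg(\varphi)|z_{0})\dif x\geq c(z_{0})\int_{Q}V(\sg(\varphi))\dif x.
\end{align*}
As $z\to z_{0}$, we have $\sup_{\xi\neq0}|k_{z}(\xi)-k_{z_{0}}(\xi)|/V(\xi)\to0$. For $|\xi|\leq1$ this follows from the continuity of $k''$, and for $|\xi|\geq1$ from the boundedness and continuity of $k'$. So for $z$ near $z_{0}$ we have $\int_{Q}k_{z}(\sg(\varphi))\dif x\geq0$ for all $\varphi$. Hence $g=k$ on an open set $\mathcal{N}\supset K$.

\emph{Step 3. Smoothing.} Take a locally finite partition of unity $(\rho_{j})\subset\hold_{c}^{\infty}(\rsym)$ such that each $\spt\rho_{j}$ is contained in $\mathcal{N}$ or misses $K$. If $\spt\rho_{j}\subset\mathcal{N}$, put $g_{j}:=g$. Otherwise let $g_{j}$ be the mollification of $g$ at a scale $\delta_{j}$, plus the constant $\Lip(g)\delta_{j}$. Each $g_{j}$ is symmetric quasiconvex, and $d_{j}:=g_{j}-g$ satisfies
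\begin{align*}
0\leq d_{j}\leq C\delta_{j},\qquad|d_{j}'|\leq C\delta_{j},\qquad|d_{j}''|\leq C.
\end{align*}
Put $\tilde g:=\sum_{j}\rho_{j}g_{j}=g+\sum_{j}\rho_{j}d_{j}$ and $f:=\tilde g+2\ell V$. Then $f$ is smooth and vanishes on $K$, and $f\geq\frac12\Phi_{0}$ by \eqref{eq:glower}. If the $\delta_{j}$ are small enough, then $f'$ and $f''$ are bounded.

It remains to show that $\tilde g+\ell V$ is symmetric quasiconvex. For fixed $z_{0}$ write
\begin{align*}
\tilde g(z)=\sum_{j}\rho_{j}(z_{0})g_{j}(z)+\sum_{j}R_{j}(z),\qquad R_{j}(z):=(\rho_{j}(z)-\rho_{j}(z_{0}))d_{j}(z).
\end{align*}
The first sum is symmetric quasiconvex. We claim that, with $C_{j}$ independent of $z$, $z_{0}$ and $\delta_{j}$,
\begin{align}\label{eq:Rj}
|R_{j}(z)-d_{j}(z_{0})\rho_{j}'(z_{0})\cdot(z-z_{0})|\leq C_{j}\delta_{j}V(z|z_{0}).
\end{align}
The expression inside the modulus equals
\begin{align*}
\big(\rho_{j}(z)-\rho_{j}(z_{0})-\rho_{j}'(z_{0})\cdot(z-z_{0})\big)d_{j}(z_{0})+(\rho_{j}(z)-\rho_{j}(z_{0}))(d_{j}(z)-d_{j}(z_{0})),
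\end{align*}
and so it is bounded by $C_{j}\delta_{j}V(z-z_{0})$. If $\dist(z_{0},\spt\rho_{j})\leq1$, then \eqref{eq:Rj} follows from \eqref{eq:Vlower}. Otherwise the expression is $\rho_{j}(z)d_{j}(z)$, and \eqref{eq:Vrel} shows that $V(z|z_{0})\geq c_{j}>0$ for all $z\in\spt\rho_{j}$ and all such $z_{0}$. This proves \eqref{eq:Rj}. If we also require $\sum_{j}C_{j}\delta_{j}\leq\ell$, then
\begin{align*}
\int_{Q}\tilde g(z_{0}+\sg(\varphi))\dif x\geq\tilde g(z_{0})-\ell\int_{Q}V(z_{0}+\sg(\varphi)|z_{0})\dif x,
\end{align*}
which is the desired inequality.
\end{proof}

\section{A singular set of full dimension: Proof of Theorem~\ref{thm:example}}\label{sec:example}
We first construct a planar map for every sequence $\omega\in\{0,1\}^{\Z}$ with $\omega_{k}=0$ for $k\leq0$. The sequence governs how quickly the Cantor set thickens near one of its points. It will be chosen in Section~\ref{sec:choice}, after the rigidity constants. All auxiliary functions and constants chosen before then are independent of $\omega$. In Sections~\ref{sec:cantor} and~\ref{sec:map}, $x$ is a point of $\R^{2}=\mathbb{C}$.

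\subsection{The Cantor set}\label{sec:cantor}
Let $T:=[-1,1]^{2}$, and let $o_{1},\dots,o_{4}$ be the points $(\pm\frac12,\pm\frac12)$. For integers $i\geq1$ and $1\leq l\leq4$ put
\begin{gather*}
\kappa_{i}:=2^{-i-2},\qquad\lambda_{i}:=\tfrac12-\kappa_{i},\qquad\delta_{i}:=\kappa_{i}/80,\\
S^{i}_{l}x:=o_{l}+\lambda_{i}x,\qquad D^{i}:=T\setminus\bigcup_{l}\operatorname{int}S^{i}_{l}T.
\end{gather*}
Consider finite words $v$ in the letters $1,\dots,4$. The words $vl$ are the \emph{children} of $v$, and the words $1^{k}$, $k\geq0$, form the \emph{spine}. Let $|v|$ be the length of $v$ and $k(v)$ the number of its initial letters $1$. The \emph{type} of $v$ is
\begin{align*}
i(v):=1+\omega_{1}+\dots+\omega_{k(v)}.
\end{align*}
Thus $i(vl)=i(v)$ for $l\neq1$, and $i(v1)\in\{i(v),i(v)+1\}$. Define maps $S_{v}x=x_{v}+r_{v}x$ by $S_{\emptyset}:=\mathrm{id}$ and $S_{vl}:=S_{v}\circ S^{i(v)}_{l}$, and put
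\begin{align*}
T_{v}:=S_{v}T,\qquad D_{v}:=S_{v}D^{i(v)},\qquad\Gamma:=\bigcap_{k}\bigcup_{|v|=k}T_{v},\qquad\{x_{*}\}:=\bigcap_{k}T_{1^{k}}.
\end{align*}
The sets $D_{v}$ cover $T\setminus\Gamma$. If $v$ is not on the spine, all its descendants have type $i(v)$. Then $\Gamma\cap T_{v}$ is a self-similar set with disjoint pieces, and
\begin{align}\label{eq:dimension}
\dimH(\Gamma\cap T_{v})=\frac{\log4}{\log(1/\lambda_{i(v)})}<2.
\end{align}
These sets cover $\Gamma\setminus\{x_{*}\}$, so $\Gamma$ is a Lebesgue nullset. Let $N_{v}$ be the open $4\delta_{i(v)}r_{v}$-neighbourhood of $D_{v}$. The \emph{relatives} of $v$ are $v$ itself, its parent and its children.

\begin{lemma}\label{lem:geometry}
The sets $N_{v}$ miss $\Gamma$ and form a locally finite family in $\R^{2}\setminus\Gamma$. If $N_{v}$ meets $N_{v'}$, then $v'$ is a relative of $v$.
\end{lemma}

\begin{proof}
Let $T_{v}^{+}:=S_{v}((1+4\delta_{i(v)})T)\supset N_{v}$. The four squares $T_{vl}^{+}$ are disjoint, and they lie in $T_{v}$ at distance at least $r_{v}\kappa_{i(v)}/2$ from $\partial T_{v}$. So $N_{v}$ and $N_{v'}$ are disjoint unless one of the words extends the other. Moreover, $T_{vll'}^{+}$ lies in $T_{vl}$ at distance at least
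\begin{align*}
\tfrac12r_{vl}\kappa_{i(vl)}\geq\tfrac3{32}r_{v}\kappa_{i(v)}>4\delta_{i(v)}r_{v}
\end{align*}
from $\partial T_{vl}$. Hence $N_{v}$ misses all the squares $T_{vll'}^{+}$, and with them $\Gamma$ and the sets $N_{v'}$ of all later descendants. Local finiteness holds because $N_{v}$ lies within distance $C2^{-|v|}$ of $\Gamma$.
\end{proof}

\subsection{The map and its range}\label{sec:map}
We need four ingredients.

\emph{A field of constant divergence.} Let $\vartheta_{i}$ be smooth, equal to $1$ near $T$ and supported in the $2\delta_{i}$-neighbourhood of $T$. Let $X_{i}\in\hold_{c}^{\infty}(\operatorname{int}T;\R^{2})$ be divergence-free and equal to $o_{l}$ near $S_{l}^{i}T$ for each $l$. One may take the rotated gradient of a test function that is suitably linear near each of the four squares. Put
\begin{align*}
\xi_{v}(x):=\vartheta_{i(v)}(S_{v}^{-1}x)(x-x_{v}),\qquad\Xi_{v}:=\xi_{v}-r_{v}X_{i(v)}\circ S_{v}^{-1}-\sum_{l=1}^{4}\xi_{vl}.
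\end{align*}
Since $x_{vl}=x_{v}+r_{v}o_{l}$, the field $\Xi_{v}$ vanishes on each $T_{vl}$. So it is supported within distance $2\delta_{i(v)}r_{v}$ of $D_{v}$. The rescaled field $r_{v}^{-1}\Xi_{v}\circ S_{v}$ depends only on $i(v)$ and $i(v1)$. By telescoping,
\begin{align}\label{eq:flux}
\sum_{v}\di\Xi_{v}=\di\xi_{\emptyset}=2\qquad\text{on }T\setminus\Gamma.
\end{align}

\emph{Cells.} A \emph{cell} is a pair $b=(v,m)$ with $m\in\Z^{2}$ and $\dist(\delta_{i}m,D^{i})\leq3\delta_{i}$, where $i=i(v)$. Its radius, local coordinate and colour are
\begin{align*}
r_{b}:=\delta_{i}r_{v},\qquad y_{b}(x):=\frac{x-x_{v}}{r_{b}}-m,\qquad c(b):=(m,|v|)\bmod2.
\end{align*}
Its \emph{disc} $\{|y_{b}|<1\}$ is contained in $N_{v}$. By Lemma~\ref{lem:geometry}, distinct cells of the same colour have disjoint discs. We fix
\begin{itemize}
\item $\eta\in\hold_{c}^{\infty}(\ball(0,0.8))$ with $\sum_{m\in\Z^{2}}\eta(\cdot-m)=1$,
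\item a smooth non-increasing function $h$ with $h=1$ on $[0,0.8]$ and $h=0$ on $[0.9,\infty)$,
\item $\chi\in\hold_{c}^{\infty}(\ball(0,1))$ with $\chi=1$ on $\ball(0,0.9)$.
\end{itemize}
Summing over the cells of a fixed word $v$, we have $\sum_{b}\eta(y_{b})\Xi_{v}=\Xi_{v}$.

\emph{Labels.} Let $v=1^{k}v_{k+1}\dots v_{j}$ with $k=k(v)$. Define $s(v)=(s_{0},s_{+},s_{-})$ by the decimal expansions
\begin{align*}
s_{0}:=0.v_{j}v_{j-1}\dots v_{k+1},\qquad s_{+}:=0.\omega_{k+1}\omega_{k+2}\dots,\qquad s_{-}:=0.\omega_{k}\omega_{k-1}\dots,
\end{align*}
where $s_{0}=0$ on the spine. As in the usual coding of a shift in symbolic dynamics, passing to a relative acts on these numbers by an affine map. Fix an injection $e\colon\mathbb{N}\times\Z^{2}\to[0,1]$. The \emph{label} of $b=(v,m)$ is
\begin{align*}
\mathbf{s}_{b}:=\big(s(v),e(i(v),m)\big)\in\R^{4}=\mathbb{C}^{2}.
\end{align*}

\emph{A slowly growing strain.} Choose $\alpha_{i}>0$ and $\phi_{i}\in\hold_{c}^{\infty}(\operatorname{int}T;\R^{2})$ such that $|\nabla\phi_{i}|\leq1$, $\nabla\phi_{i}=\alpha_{i}I/\sqrt2$ on $S_{1}^{i}T$, and $\phi_{i}=0$ on $S_{l}^{i}T$ for $l\neq1$.

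We now define $U\colon\R^{2}\to\R^{n-2}$. Its last $130$ components are grouped like the rows in Section~\ref{sec:rigid}, and all others are zero. In the first three sums below, $b=(v,m)$ runs through the cells of colour $c$:
\begin{align}\label{eq:U}
\begin{aligned}
U^{Z,c}&:=\sum_{b}a_{i(v)}\,\mathbf{j}_{i(v)}\big(\eta(y_{b})\Xi_{v}\big),&\qquad U^{\Psi,c}&:=\sum_{b}r_{b}h(|y_{b}|)y_{b},\\
U^{H,c}&:=\sum_{b}r_{b}\chi(y_{b})\big(\tfrac12y_{b}^{2},\,y_{b}\mathbf{s}_{b}\big),&U^{Y}&:=\sum_{k\geq0}r_{1^{k}}\,\phi_{i(1^{k})}\circ S_{1^{k}}^{-1}.
\end{aligned}
\end{align}
The products in $U^{H,c}$ are complex, so $U^{H,c}$ takes values in $\mathbb{C}^{3}=\R^{6}$. The map $\mathbf{j}_{i}\colon\R^{2}\to(\R^{2})^{4}$ is the inclusion of the factor with number $i\bmod4$. The constants $a_{i}>0$ are so small that each term of $U^{Z,c}$ has gradient at most $1$. This is possible because, up to translation and scaling, there are only finitely many terms of each type.

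For $x\in T\setminus\Gamma$ we write $z(x):=\iota(\nabla U(x))=t(x)J+w(x)$. We also put
\begin{align*}
d(z):=\dist(z,\{\tau J\colon\tau\geq0\})\geq|Pz|.
\end{align*}

\begin{lemma}\label{lem:U}
The map $U$ belongs to $\sobo^{1,p}$ for all $p<\infty$, is locally Lipschitz outside $\{x_{*}\}$, and is smooth outside $\Gamma$. It is not of class $\hold^{1}$ near any point of $\Gamma$. There is an absolute constant $R_{0}$ such that, for all $v$ and $x\in D_{v}$,
\begin{align}\label{eq:level}
d(z(x))\leq R_{0},\qquad\Big|t(x)-\sum_{0\leq k<k(v)}\alpha_{i(1^{k})}\Big|\leq1.
\end{align}
\end{lemma}

\begin{proof}
The sums are locally finite outside $\Gamma$. In each of the first three, the terms are test functions with disjoint supports and uniformly bounded gradients. So these sums are Lipschitz with an absolute constant. The $k$-th term of $U^{Y}$ is supported in $\operatorname{int}T_{1^{k}}$ and has gradient at most $1$. This proves the regularity assertions. Every neighbourhood of a point of $\Gamma$ contains the disc of a cell $b$, and on this disc $\nabla U^{\Psi,c(b)}$ takes both values $I$ and $0$. Hence $\nabla U$ is discontinuous at that point.

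Let $x\in D_{v}$. At $x$, the $k$-th term of $\nabla U^{Y}$ equals $\alpha_{i(1^{k})}I/\sqrt2$ if $k<k(v)$, and it vanishes if $k>k(v)$. This gives the estimate for $t(x)$, hence $t(x)\geq-1$, and an absolute bound for $|w(x)|$.
\end{proof}

Let $W_{i}\subset\BB_{R_{0}}$ be the closure of the set of all values $w(x)$, where $\omega$ runs through \emph{all} sequences as above and $x\in T_{11}\cap D_{v}$ for some $v$ with $i(v)\in\{i,i+1\}$. So $W_{i}$ does not depend on $\omega$.

\begin{lemma}\label{lem:cellular}
Each $W_{i}$ is cellular.
\end{lemma}

\begin{proof}
Conditions \ref{W1}--\ref{W3} pass to closures, so we need only consider the values $w(x)$ just described. By Lemma~\ref{lem:geometry}, a cell whose disc contains such a point $x$ belongs to a non-empty word of type $i-1$, $i$, $i+1$ or $i+2$.

These types are distinct modulo $4$. For each of them, say $j\geq1$, take the trace of the block with number $j\bmod4$ in $Z_{c}w(x)$ and divide it by $a_{j}$. By \eqref{eq:flux}, the sum over $j$ and $c$ equals $2$. This is \ref{W1}.

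The gradient of $y\mapsto h(|y|)y$ is $h(|y|)I+h'(|y|)\,y\otimes y/|y|\leq I$. It equals $I$ on $\spt\eta$, and \ref{W2} follows.

We turn to \ref{W3}. If $\Psi_{c}w(x)\neq0$, then $|y_{b}(x)|<0.9$ for a cell $b=(v,m)$ of colour $c$. Near $x$, the map $U^{H,c}$ is holomorphic with complex derivative $(y_{b},\mathbf{s}_{b})$. Thus $H_{c}^{-}w(x)=0$, and it remains to write $w(x)$ as one smooth function of $(y_{b}(x),\mathbf{s}_{b})$, the same for all such $b$ and all $\omega$.

Let the \emph{class} of $b$ consist of $i(v)$, $m$, the parity of $|v|$, and the first two decimals of each of $s_{0},s_{+},s_{-}$. The class determines the following data.
\begin{itemize}
\item The last letter of $v$, and which relatives of $v$ lie on the spine. Indeed, $v$ lies on the spine exactly if the first decimal of $s_{0}$ is zero, and its parent does exactly if the second decimal is zero.
\item For each relative $v'$, the numbers $k(v')-k(v)$ and $k(v'1)-k(v)$. They lie in $\{-1,0,1,2\}$, so the types $i(v')$ and $i(v'1)$ are determined as well. So is the map $S_{v}^{-1}\circ S_{v'}$.
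\item For each relative $v'$, an affine map that sends $s(v)$ to $s(v')$. Indeed, each of the three expansions is left unchanged, loses its first digit, or receives a known digit in front.
\end{itemize}
The term of $U^{Y}$ that belongs to $1^{k}$ contributes to $w$ only on $D_{1^{k}}$, because elsewhere its gradient is a multiple of $I$. So by Lemma~\ref{lem:geometry}, only those terms of \eqref{eq:U} that belong to relatives of $v$ contribute to $w$ on the disc of $b$. By the list above, the sum of their contributions is a smooth function of $(y_{b},\mathbf{s}_{b})$, affine in $\mathbf{s}_{b}$, which depends only on the class of $b$.

There are finitely many classes of type at most $i+2$. Two distinct classes of colour $c$ differ in $(i(v),m)$ or in one of the six decimals. As all digits are at most $4$, their sets of labels have positive distance. We can therefore join the finitely many functions by cut-off functions of $\mathbf{s}_{b}$. This gives $G_{c}$.
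\end{proof}

\subsection{The integrand}\label{sec:choice}
Put $R_{1}:=R_{0}+1$, $\lambda:=4R_{1}+2$ and $R:=R_{1}+1+C\lambda$, where $C$ is the constant of Lemma~\ref{lem:trunc} for the projection onto $J^{\perp}$. Let $\Phi_{i}$ and $\Lambda_{i}$, $i\geq1$, be given by Proposition~\ref{prop:rigid} for $W_{i}$ and $R$.

We now choose $\omega$. Let $0=k_{1}<k_{2}<\dots$, and let $\omega_{k}=1$ exactly for $k\in\{k_{2},k_{3},\dots\}$. Put $\tau_{i}:=\sum_{j<i}\alpha_{j}(k_{j+1}-k_{j})$. We let the $k_{i}$ grow so quickly that
\begin{align}\label{eq:tau}
\tau_{i}\geq4\tau_{i-1}\qquad\text{and}\qquad\tau_{i}\geq A_{0}\max\{\Lambda_{1},\Lambda_{i}\}\qquad\text{for }i\geq2,
\end{align}
where $A_{0}=A_{0}(n)\geq6$ is fixed below. By \eqref{eq:level},
\begin{align}\label{eq:window}
\tau_{i}-1\leq t(x)\leq\tau_{i+1}+1\qquad\text{if }x\in D_{v}\text{ and }i(v)=i.
\end{align}
Choose $\theta_{i}\in\hold^{\infty}(\R;[0,1])$, uniformly bounded in $\hold^{2}$, supported in $(\tau_{i}+1,\tau_{i+2}-1)$ and equal to $1$ on $[\tau_{i}+3,\tau_{i+2}-3]$. For $i=1$ we replace both left endpoints by $-\infty$. Let $\Phi_{0}$ be the convolution of the convex function $(d-R_{1})_{+}$ with an even mollifier supported in the unit ball. It is convex, satisfies $\Phi_{0}\geq(d-R_{1})_{+}$, and vanishes where $d\leq R_{0}$. Define
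\begin{align*}
\Phi(z):=\Phi_{0}(z)+\sum_{i\geq1}\theta_{i}(t)\Phi_{i}(w),\qquad z=tJ+w.
\end{align*}
At most two terms of the sum are non-zero at any point. So $\Phi\geq0$ is smooth, and $\Phi'$ and $\Phi''$ are bounded. If $x\in T_{11}\cap D_{v}$ and $\theta_{i}(t(x))\neq0$, then $i(v)\in\{i,i+1\}$ by \eqref{eq:window}, and so $w(x)\in W_{i}$. Hence
\begin{align}\label{eq:zero}
\Phi(z(x))=0\qquad\text{for all }x\in T_{11}\setminus\Gamma.
\end{align}

\begin{proposition}\label{prop:R}
If $A_{0}$ is large enough, then $\Phi$ satisfies \eqref{eq:R} for some $\ell>0$.
\end{proposition}

\begin{proof}
Constants $C$ depend only on $n$. Fix $z_{0}=t_{0}J+w_{0}$ and $\varphi\in\hold_{c}^{\infty}(Q;\R^{n})$. In this proof we write $z=tJ+w:=z_{0}+\sg(\varphi)$ on $\R^{n}$, and
\begin{align*}
\mathcal{V}:=\int_{Q}V(z|z_{0})\dif x,\qquad\mathcal{P}:=\int_{Q}\Phi(z)\dif x.
\end{align*}
We show that $\mathcal{V}\leq C\Lambda_{1}\mathcal{P}$. The function $z\mapsto|z|-z\cdot J$ is $2$-Lipschitz and vanishes where $d=0$. Thus
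\begin{align}\label{eq:cone}
|z|-t\leq2d(z),\qquad\jb{z}-t\leq1+2d(z),\qquad d(z)\leq R_{1}+\Phi(z).
\end{align}
In particular, $\mathcal{V}=\int_{Q}\jb{z}\dif x-\jb{z_{0}}\leq\int_{Q}(\jb{z}-t)\dif x\leq C+2\mathcal{P}$. We may therefore assume that $\mathcal{P}\leq1$. Then $d(z_{0})\leq R_{1}+1$ by Jensen's inequality.

\emph{Step 1. Truncation.} We have $|\A\varphi|=|w-w_{0}|\leq\Phi(z)+2R_{1}+1$. So $|\A\varphi|\leq2\Phi(z)$ wherever $|\A\varphi|>\lambda$. Lemma~\ref{lem:trunc} thus gives $O$ and $\psi$ with
\begin{align}\label{eq:O}
|O|\leq C\mathcal{P}.
\end{align}
Write $\tilde z=\tilde tJ+\tilde w:=z_{0}+\sg(\psi)$ and $\sigma:=\int_{\R^{n}}|\sg(\psi)|^{2}\dif x<\infty$. Then $|\tilde w|\leq R$, we have $\tilde z=z$ a.e.\ outside $O$, and $\psi$ vanishes outside $Q':=Q\cup O$.

\emph{Step 2. Rigidity.} If $t_{0}<2\tau_{2}$, put $i:=1$ and $\tau:=\tau_{2}$. Otherwise choose $i\geq2$ with $2\tau_{i}\leq t_{0}<2\tau_{i+1}$, and put $\tau:=\tau_{i}$. In both cases \eqref{eq:tau} gives
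\begin{align}\label{eq:choicei}
\theta_{i}=1\ \text{ on }[t_{0}-\tfrac\tau2,t_{0}+\tfrac\tau2],\qquad\Lambda_{i}\leq\frac{\tau}{A_{0}},\qquad\Lambda_{i}\leq\Lambda_{1}\jb{z_{0}}.
\end{align}
At a.e.\ point of $Q\setminus O$ with $|\tilde t-t_{0}|\leq\tau/2$ we thus have $\Phi_{i}(\tilde w)\leq\Phi(z)$. Elsewhere we use $\Phi_{i}\leq1$. By Lemmas~\ref{lem:trunc} and~\ref{lem:admissible}, estimate \eqref{eq:rigid} and Chebyshev's inequality,
\begin{align*}
\sigma\leq C\int_{Q'}|\tilde w-w_{0}|^{2}\dif x\leq C\Lambda_{i}\int_{Q'}\Phi_{i}(\tilde w)\dif x\leq C\Lambda_{i}\Big(\mathcal{P}+|O|+\frac{4\sigma}{\tau^{2}}\Big).
\end{align*}
For large $A_{0}=A_{0}(n)$ the last term can be absorbed. With \eqref{eq:O} and \eqref{eq:choicei} we get
\begin{align}\label{eq:sigma}
\sigma\leq C\Lambda_{i}\mathcal{P}\leq C\Lambda_{1}\jb{z_{0}}\mathcal{P}.
\end{align}

\emph{Step 3. Conclusion.} By \eqref{eq:Vbounds}, $\int_{Q\setminus O}V(z|z_{0})\dif x\leq\sigma/\jb{z_{0}}$. On $O$ we use \eqref{eq:Vrel} and \eqref{eq:cone}:
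\begin{align*}
V(z|z_{0})=\jb{z}-\frac{1+tt_{0}+w\cdot w_{0}}{\jb{z_{0}}}\leq1+3d(z)+\frac{\jb{z_{0}}-t_{0}}{\jb{z_{0}}}\,t.
\end{align*}
Here $0\leq\jb{z_{0}}-t_{0}\leq1+2d(z_{0})\leq C$, and $\int_{O}d(z)\dif x\leq\mathcal{P}+(R_{1}+1)|O|$. Since $\nabla(\varphi-\psi)$ has integral zero and vanishes outside $O$,
\begin{align*}
\int_{O}t\dif x=\int_{O}\tilde t\dif x\leq(\jb{z_{0}}+1)|O|+\sigma.
\end{align*}
Altogether, $\mathcal{V}\leq C(\mathcal{P}+|O|+\sigma/\jb{z_{0}})$. By \eqref{eq:O} and \eqref{eq:sigma}, this is at most $C\Lambda_{1}\mathcal{P}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
By Proposition~\ref{prop:R}, we can apply Proposition~\ref{prop:envelope} to $\Phi$. We obtain a smooth $f\geq\frac12\Phi_{0}\geq0$ with bounded $f'$ and $f''$ which satisfies \ref{H1}--\ref{H3}. On $\operatorname{int}T_{11}\times\R^{n-2}$ put
\begin{align*}
u(x',x''):=\big(0,\sqrt2\,U(x')\big).
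\end{align*}
Then $\sg(u)=\iota(\nabla U)$, so $f(\sg(u))=0$ a.e.\ by \eqref{eq:zero}. Since $u$ is a Sobolev map and $f,f^{\infty}\geq0$, \eqref{eq:min} holds.

By Lemma~\ref{lem:U}, $\Sigma_{u}=(\Gamma\cap T_{11})\times\R^{n-2}$. The squares $T_{1^{k}2}$ converge to $x_{*}\in\operatorname{int}T_{11}$, and their types tend to infinity. Hence the dimensions in \eqref{eq:dimension} tend to $2$, and $\Sigma_{u}$ has dimension $n$ in every neighbourhood of $(x_{*},0)$. We move this point to the origin and pass to $u(\rho\,\cdot)/\rho$ with small $\rho>0$, which gives a minimiser on $\ball(0,1)$.

Finally, we replace $f$ by $f(z)+\frac14z\cdot J$. This does not affect \ref{H1}--\ref{H3}, nor, by the Gau\ss--Green formula, \eqref{eq:min}. By \eqref{eq:cone}, the new integrand is at least $\frac14|z|-\frac12R_{1}$.
\end{proof}

\subsection{Full gradients: Proof of Corollary~\ref{cor:gradients}}
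\emph{Ad \ref{it:BV}.} Carry out the construction in dimension $n+N$, and let $f\geq0$ be the integrand before the linear term is added. For $\xi\in\R^{N\times n}$ put
\begin{align*}
f_{1}(\xi):=f\Big(\frac1{\sqrt2}\begin{pmatrix}0&\xi^{\top}\\\xi&0\end{pmatrix}\Big).
\end{align*}
Quasiconvexity may be tested with periodic maps \cite[Ch.~5]{Dac}. Testing \ref{H3} with maps $(0,\sqrt2\varphi(x_{1},\dots,x_{n}))$ shows that $f_{1}-\ell V$ is quasiconvex. Let $u$ consist of the last $N$ components of $U$, regarded as a function of $n$ variables and rescaled as before. Then $f_{1}\geq0$ and $f_{1}(\nabla u)=0$ a.e., which proves \ref{it:BV}.

\emph{Ad \ref{it:p}.} Restrict $u$ to a ball on which it is Lipschitz and on which $\dimH\Sigma_{u}>s$, and rescale. Let $\varrho\colon\R\to[0,\infty)$ be smooth, convex and non-decreasing, with $\varrho(\jb{\nabla u}^{p})=0$ a.e.\ and $\varrho'=1$ near $+\infty$. Put $f_{p}:=f_{1}+\varrho(\jb{\cdot}^{p})$. Since $V''$ is positive definite, $\ell V+\varrho(\jb{\cdot}^{p})-\ell_{p}\jb{\cdot}^{p}$ is convex for small $\ell_{p}>0$. So $f_{p}-\ell_{p}\jb{\cdot}^{p}$ is quasiconvex. The growth bounds hold because $f_{1}\geq0$ has bounded first and second derivatives. Again $f_{p}\geq0=f_{p}(\nabla u)$.

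\emph{Ad \ref{it:poly}.} It suffices to treat $\R^{128\times2}$, since the squares of all further entries can be added to the integrand. Fix $v=1^{k}2$, with $k\geq2$ so large that the dimension in \eqref{eq:dimension} exceeds $s-n+2$. Let $u$ consist of the components $U^{Z,c},U^{\Psi,c},U^{H,c}$ on $\operatorname{int}T_{v}$. Identify $\R^{128\times2}$ with a subspace of $J^{\perp}$ by means of $\iota$. On $T_{v}$, $\nabla U^{Y}$ is a multiple of $I$, so $\nabla u=w\in W_{i(v)}$ a.e. Apply Proposition~\ref{prop:rigid} to $W_{i(v)}$ with radius $R_{0}+4$. Let $\Phi$ now denote the restriction of the resulting function to $\R^{128\times2}$, and put $K:=W_{i(v)}\cap\R^{128\times2}\subset\BB_{R_{0}}$ and $\ell:=1/(4\Lambda)$.

Let $\mathbf{M}(\xi)$ be the vector of all entries and minors of $\xi$. On the convex hull of $\mathbf{M}(\BB_{R_{0}+3})$ define the convex function
\begin{align*}
G(X):=\min\Big\{\int(\Phi-2\ell|\cdot|^{2})\dif\mu\colon\ \mu\text{ a probability measure on }\BB_{R_{0}+3},\ \int\mathbf{M}\dif\mu=X\Big\}.
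\end{align*}
Linear functions of $\mathbf{M}(\xi)$ are harmonic in $\xi$, so they have no local extremum unless they vanish. Hence $\mathbf{M}(\BB_{R_{0}+2})$ is a compact subset of the interior of this hull. Take the supremum of the affine functions that support $G$ at points of this subset, and compose it with $\mathbf{M}$. We obtain a polyconvex $g$ with $|g|\leq C\jb{\cdot}^{2}$ and $g=G\circ\mathbf{M}$ on $\BB_{R_{0}+2}$.

Let $\xi\in\BB_{R_{0}+2}$, and let $\mu$ be optimal for $X=\mathbf{M}(\xi)$. Then $\mu$ and its translates are admissible, and
\begin{align*}
g(\xi)+2\ell|\xi|^{2}=\int\Phi\dif\mu-2\ell\Var(\mu)\geq\frac12\int\Phi\dif\mu.
\end{align*}
By \eqref{eq:rigid}, the last integral vanishes only if $\xi\in K$. If $\xi$ is close to $\xi_{0}\in K$, apply \eqref{eq:rigid} to the translate of $\mu$ with barycentre $\xi_{0}$. Since $\Phi''$ is uniformly continuous, Taylor's formula gives $\int\Phi\dif\mu-\Phi(\xi)\geq2\ell\Var(\mu)$. Thus $g+2\ell|\cdot|^{2}$ equals $\Phi$ near $K$ and is positive on $\BB_{R_{0}+2}\setminus K$.

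The mollifications $g_{\delta}$ are polyconvex. Let $\rho$ be a cut-off function that equals $1$ near $K$ and is supported where $g$ is smooth. Then $\rho(g-g_{\delta})\to0$ in $\hold^{2}$. So for small $\delta$ the smooth function
\begin{align*}
\tilde f:=g_{\delta}+\rho(g-g_{\delta})+2\ell|\cdot|^{2}
\end{align*}
vanishes on $K$ and is non-negative on $\BB_{R_{0}+2}$, and $\tilde f-\ell|\cdot|^{2}$ is polyconvex. As in \cite{GT}, we finish with a regularised maximum. Let $\widetilde{\max}$ be the convolution of $\max\colon\R^{2}\to\R$ with an even mollifier supported in $\ball(0,\frac12)$, and put
\begin{align*}
f(\xi):=\widetilde{\max}\big(\tilde f(\xi),\,A(|\xi|^{2}-(R_{0}+1)^{2})\big).
\end{align*}
For large $A$, the function $f$ is non-negative, equals $\tilde f$ on $\BB_{R_{0}}$, and equals the second argument outside a compact set. Finally, $f-\ell|\cdot|^{2}$ is polyconvex, because $\widetilde{\max}$ is convex, is non-decreasing in both variables, and commutes with the addition of a number to both. Since $f(\nabla u)=0$ a.e., restricting $u$ to a ball centred on $\Gamma$ and rescaling completes the proof. \qed

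\subsection{Remarks and extensions}
We close with three questions that our results do not answer.

First, we do not know the optimal gauge in Theorem~\ref{thm:size}\,\ref{it:log}. The singular set in Theorem~\ref{thm:example} is a countable union of sets of dimension less than $n$. It rules out every gauge $r^{n-\delta}$, but it says nothing about the exponent $\frac14$.

Second, for symmetric gradients the example needs large $n$. Whether $\dimH\Sigma_{u}<n$ holds on $\bd$ for $n=2$ or $n=3$ remains open.

Third, our integrand has bounded second derivatives, but we do not obtain the decay $|f''(z)|\leq C\jb{z}^{-1}$ of the area integrand. This decay is not among the hypotheses of \cite{G}, and we do not know whether adding it restores a dimension bound.

\begin{thebibliography}{99}
\bibitem{AF} E.~Acerbi, N.~Fusco, \emph{An approximation lemma for $W^{1,p}$ functions}, in: Material Instabilities in Continuum Mechanics, Oxford Univ. Press, 1988, 1--5.
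\bibitem{ACD} L.~Ambrosio, A.~Coscia, G.~Dal Maso, \emph{Fine properties of functions with bounded deformation}, Arch. Ration. Mech. Anal. 139 (1997), 201--238.
\bibitem{BKK} J.~M.~Ball, B.~Kirchheim, J.~Kristensen, \emph{Regularity of quasiconvex envelopes}, Calc. Var. Partial Differential Equations 11 (2000), 333--359.
\bibitem{BK} M.~B\"arlin, K.~Ke\ss ler, \emph{Partial regularity for $\mathbb{A}$-quasiconvex functionals}, arXiv:2203.00153.
\bibitem{BGS} L.~Beck, F.~Gmeineder, M.~Sch\"affner, \emph{Non-uniformly elliptic variational problems on BV}, arXiv:2601.23195.
\bibitem{BDG} D.~Breit, L.~Diening, F.~Gmeineder, \emph{On the trace operator for functions of bounded $\mathbb{A}$-variation}, Anal. PDE 13 (2020), 559--594.
\bibitem{Dac} B.~Dacorogna, \emph{Direct Methods in the Calculus of Variations}, 2nd ed., Springer, 2008.
\bibitem{DKMS} C.~De Filippis, J.~Kristensen, G.~Mingione, A.~Strong, \emph{The singular set of minima of multiple integrals}, arXiv:2609.11546.
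\bibitem{Dor} J.~R.~Dorronsoro, \emph{A characterization of potential spaces}, Proc. Amer. Math. Soc. 95 (1985), 21--31.
\bibitem{Ev} L.~C.~Evans, \emph{Quasiconvexity and partial regularity in the calculus of variations}, Arch. Ration. Mech. Anal. 95 (1986), 227--252.
\bibitem{Fr} F.~Franceschini, \emph{Partial regularity for $BV^{\mathcal{B}}$ minimizers}, arXiv:2310.20002.
\bibitem{G20} F.~Gmeineder, \emph{The regularity of minima for the Dirichlet problem on BD}, Arch. Ration. Mech. Anal. 237 (2020), 1099--1171.
\bibitem{G} F.~Gmeineder, \emph{Partial regularity for symmetric quasiconvex functionals on BD}, J. Math. Pures Appl. 145 (2021), 83--129; arXiv:1903.08639, whose numbering we use.
\bibitem{GK} F.~Gmeineder, J.~Kristensen, \emph{Partial regularity for BV minimizers}, Arch. Ration. Mech. Anal. 232 (2019), 1429--1473.
\bibitem{GT} A.~Guerra, R.~Tione, \emph{A singular minimizer of a smooth strongly polyconvex functional in two dimensions}, arXiv:2609.32404.
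\bibitem{ILR} C.~Irving, Z.~Li, B.~Rai\c{t}\u{a}, \emph{Partial regularity for $\mathscr{A}$-quasiconvex variational problems of linear growth}, arXiv:2604.07538.
\bibitem{KM} J.~Kristensen, G.~Mingione, \emph{The singular set of Lipschitzian minima of multiple integrals}, Arch. Ration. Mech. Anal. 184 (2007), 341--369.
\bibitem{MS} C.~Mooney, O.~Savin, \emph{Some singular minimizers in low dimensions in the calculus of variations}, Arch. Ration. Mech. Anal. 221 (2016), 1--22.
\bibitem{MSv} S.~M\"uller, V.~\v{S}ver\'ak, \emph{Convex integration for Lipschitz mappings and counterexamples to regularity}, Ann. of Math. 157 (2003), 715--742.
\bibitem{Ri} F.~Rindler, \emph{Lower semicontinuity for integral functionals in the space of functions of bounded deformation via rigidity and Young measures}, Arch. Ration. Mech. Anal. 202 (2011), 63--113.
\bibitem{SY} V.~\v{S}ver\'ak, X.~Yan, \emph{Non-Lipschitz minimizers of smooth uniformly convex functionals}, Proc. Natl. Acad. Sci. USA 99 (2002), 15269--15276.
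\bibitem{Zh} K.~Zhang, \emph{A construction of quasiconvex functions with linear growth at infinity}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 19 (1992), 313--326.
\end{thebibliography}

\end{document}
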